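\documentclass[a4paper,10pt,twoside,notitlepage]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\weak}{\rightharpoonup}
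\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\title[Inverse problem for rough porous medium equations]{Unique determination of bounded measurable coefficients in porous medium equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the inverse boundary value problem for the porous medium equation $\rho\partial_tu-\Div(\gamma\nabla u^m)+qu=0$, $m>1$, on a Lipschitz domain of any dimension $n\geq2$. We prove that the Dirichlet-to-Neumann map determines $\rho$, $\gamma$ and $q$ when all three are merely bounded and measurable. It suffices to apply boundary values that are affine in space and to record the total flux. At this regularity the linear Calder\'on problem has recently been shown to have counterexamples. We also treat measurements on an arbitrary open part of the boundary, and measurable anisotropic conductivities with continuous conformal class, and there we find the exact gauge. The proof uses neither a linear uniqueness theorem nor elliptic unique continuation. We show that the states reachable from the boundary define a conditional expectation which commutes with the diffusion, and then that this conditional expectation is the identity.
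\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec: intro}

The Calder\'on problem \cite{Cal80} asks whether a bounded, measurable, uniformly positive conductivity $\gamma$ is determined by the Dirichlet-to-Neumann (DN) map of the equation
\begin{equation}\label{eq: conductivity}
\Div(\gamma\nabla v)=0\quad\text{in }\Omega\subset\R^n.
\end{equation}
In the plane the answer is affirmative \cite{AP06}. For $n\geq3$ uniqueness holds for smooth \cite{SU87}, Lipschitz \cite{CR16} and $W^{1,n}$ conductivities \cite{Hab15,CJLT26}, and for $n=3$ also in H\"older classes with exponent close to one \cite{Liu26}. The smooth anisotropic problem with partial data is treated in the preprint \cite{OAI26b}. In Calder\'on's original class, however, the preprint \cite{OAI26a} constructs two different scalar conductivities on a ball in $\R^3$ with the same DN map. The unique continuation principle (UCP) also fails for rough coefficients, already for H\"older continuous matrices \cite{Mil74}.

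There are two known ways in which a change of model can make an inverse problem easier. The first is nonlocality. The strong UCP of the fractional Laplacian \cite{GSU20} has recently led to uniqueness for the fractional conductivity equation with $L^\infty$ conductivities \cite{UZ26}. The second is nonlinearity, which has been used to solve geometric problems with smooth coefficients \cite{KLU18,FO20,LLLS21}. In this article we show that the nonlinearity of the porous medium equation gives uniqueness in the whole class of bounded measurable conductivities, in every dimension $n\geq 2$.

\subsection{Local and nonlocal porous medium equations}

Let $\Omega\subset\R^n$, $n\geq2$, be a bounded connected Lipschitz domain, and let $T>0$ and $m>1$. We consider the \emph{porous medium equation} (PME) with absorption
\begin{equation}\label{eq: PME}
\begin{cases}
\rho\partial_tu-\Div(A\nabla u^m)+qu=0&\text{in }\Omega\times(0,T),\\
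u^m=f&\text{on }\partial\Omega\times(0,T),\\
u(0)=0&\text{in }\Omega,
\end{cases}
\end{equation}
and refer to \cite{Vaz07} for its background. We call $(\rho,A,q)$ \emph{admissible} if all three coefficients are bounded and measurable, the matrix $A$ is symmetric, and $\rho\geq c$, $A\geq cI$, $q\geq0$ for some $c>0$. The DN map of \eqref{eq: PME} is formally given by
\[
\langle\Lambda f,g\rangle(t)=\int_{\partial\Omega}g\,A\nabla u^m(t)\cdot\nu\,dS
\]
(see Section~\ref{subsec: DN}). If two triples are given, then $\Lambda_1,\Lambda_2$ denote their DN maps.

The inverse problem for the PME was first studied by C\^arstea, Ghosh and Nakamura \cite{CGN21}. C\^arstea, Ghosh and Uhlmann \cite{CGU21} determined smooth coefficients $(\rho,\gamma I,q)$ from full data in finite time, allowing also certain nonlinear absorption terms. They obtained a partial data result when $\gamma=1$. Doubly nonlinear equations are considered in \cite{CG26}, and nonlocal porous medium equations by Li \cite{Li21} and by Lin and Zimmermann \cite{LZ23}. The latter article is the starting point of the present one.

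In \cite{CGN21,CGU21,LZ23} one lets the amplitude of the data tend to infinity. The leading term of the measurement is the DN map of the linear elliptic operator, and a uniqueness theorem for that map identifies the operator. The next term gives $\rho$ and $q$. For this reason the main theorem of \cite{LZ23} assumes that the linear inverse problem is uniquely solvable and that the UCP holds. Its authors expect that nonuniqueness for the linear problem is inherited by the nonlinear one. For second order operators, where linear uniqueness does fail, this leads to the following question.

\begin{question}\label{question}
Does the DN map of the PME determine bounded measurable coefficients $(\rho,\gamma I,q)$, although the DN map of \eqref{eq: conductivity} does not determine $\gamma$?
\end{question}

\subsection{Inverse problem with measurable coefficients}

Fix a Lipschitz function $f_0\geq0$ on $\partial\Omega$ which is not identically zero, and set
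\[
\Gamma=\{f_0>0\},\qquad \cO=\R^n\setminus(\partial\Omega\setminus\Gamma).
\]
Let $X(f_0)$ be the set of boundary data $f(x,t)=f_0(x)\ell(x,t)$, where $\ell$ is affine in $x$, nonnegative for $x\in\overline\Omega$, and a step function of $t$ with finitely many steps. Thus only $n+1$ spatial profiles occur. Our main result answers Question~\ref{question}.

\begin{theorem}\label{thm: main}
Let $\Omega\subset\R^n$, $n\geq2$, be a bounded connected Lipschitz domain, $T>0$ and $m>1$. Let $(\rho_j,\gamma_jI,q_j)$, $j=1,2$, be admissible. If
\[
\langle\Lambda_1f,1\rangle=\langle\Lambda_2f,1\rangle\ \text{ on }(0,T)\quad\text{for all }f\in X(1),
\]
then $\rho_1=\rho_2$, $\gamma_1=\gamma_2$ and $q_1=q_2$ a.e. in $\Omega$.
\end{theorem}

In particular, the PME distinguishes the two conductivities of \cite{OAI26a}. So the expectation mentioned above does not hold for second order operators.

Theorem~\ref{thm: main} is a special case of a result for partial data. We call $A$ \emph{conformally continuous} if $\widehat A=(\det A)^{-1/n}A$ is continuous on $\overline\Omega$. This holds for any product of a measurable scalar and a continuous positive definite matrix. For a bi-Lipschitz map $F$ we write
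\[
F^*A=|\det DF|\,DF^{-1}(A\circ F)DF^{-\mathsf T},\qquad F^*\rho=|\det DF|\,\rho\circ F .
\]

\begin{theorem}[Partial data]\label{thm: partial}
Let $\Omega,T,m$ be as in Theorem~\ref{thm: main}, and let $(\rho_j,A_j,q_j)$, $j=1,2$, be admissible with $A_j$ conformally continuous. Assume that
\begin{equation}\label{eq: same data}
\langle\Lambda_1f,f_0\rangle=\langle\Lambda_2f,f_0\rangle\ \text{ on }(0,T)\quad\text{for all }f\in X(f_0).
\end{equation}
Then there are a bi-Lipschitz homeomorphism $F$ of $\overline\Omega$ with $F|_\Gamma=\mathrm{id}$ and a function $\phi>0$ with $\phi,1/\phi\in L^\infty(\Omega)$ such that
\begin{gather}
\Div(A_1\nabla\phi)=0\ \text{ in }\Omega,\qquad\phi=1\ \text{ on }\Gamma,\label{eq: phi}\\
F^*A_2=\phi^2A_1,\qquad F^*\rho_2=\phi^{1+1/m}\rho_1,\qquad F^*q_2=\phi^{1+1/m}q_1.\label{eq: gauge}
\end{gather}
If $\Gamma=\partial\Omega$, then $\phi=1$. If $A_1$ and $A_2$ are scalar, then $F=\mathrm{id}$.
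\end{theorem}

Here $\phi=1$ on $\Gamma$ means that $\zeta(\phi-1)\in H^1_0(\Omega)$ for all $\zeta\in C_c^\infty(\cO)$. Similarly, $A_1\nabla\phi\cdot\nu=0$ on $\Gamma$ will mean that $\int_\Omega A_1\nabla\phi\cdot\nabla\zeta\,dx=0$ for all such $\zeta$. The information contained in the partial DN map can now be described exactly.

\begin{corollary}\label{cor: exact}
Let the coefficients be as in Theorem~\ref{thm: partial}, and let $\Gamma\subset\partial\Omega$ be open and nonempty. The following are equivalent.
\begin{enumerate}[(i)]
\item $\langle\Lambda_1f,g\rangle=\langle\Lambda_2f,g\rangle$ for all boundary data $f\geq0$ and all Lipschitz functions $g$, both vanishing on $\partial\Omega\setminus\Gamma$.
\item There are $F$ and $\phi$ as in Theorem~\ref{thm: partial} with $A_1\nabla\phi\cdot\nu=0$ on $\Gamma$.
\end{enumerate}
\end{corollary}

\begin{remark}
If the conductivities are scalar and $\rho_1=\rho_2$, then \eqref{eq: gauge} forces $\phi=1$. Hence, for a known porosity such as $\rho=1$, an arbitrarily small boundary patch determines bounded measurable $\gamma$ and $q$. In Corollary~\ref{cor: exact} the function $\phi-1$ has zero Cauchy data on $\Gamma$, so $\phi\neq1$ can occur only if the UCP fails for $A_1$.
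\end{remark}

\begin{remark}
Conformal continuity enters only through Theorem~\ref{thm: rigidity}. We do not know whether it can be dropped. We make no claim about the nonlocal equation of \cite{LZ23}.
\end{remark}

\subsection{Ideas of the proof}

For simplicity let $f_0=1$. We regard the two media as one system, driven by the same boundary values, and study the closed linear span of its reachable states.
\begin{enumerate}[(i)]
\item A state which is followed by very large boundary values becomes, after rescaling, a small perturbation of the zero state. Hence the span is invariant under the linearization of the PME along solutions $U$ that start from zero.
\item If $U$ increases in time, then the adjoint of this degenerate linear equation has the backward uniqueness property. We deduce that the projection onto the span commutes with the diffusion operator and with multiplication by $U$. It is therefore a conditional expectation $E$.
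\item On a single medium $E$ is the identity. To see this we apply $E$ to an inversion. The averaged map has degree one, but it loses a fixed fraction of volume wherever $E$ averages over more than one point.
\item On the two media together, equality of the measurements shows that the span is not the whole space. Then $E$ pairs each point of the first medium with one point of the second, and this defines $F$.
\end{enumerate}

Several classical ideas are used. Comparing two systems through their joint reachable set is familiar from realization theory \cite{Sus77}. Backward uniqueness is proved by logarithmic convexity \cite{AN67}. Step (iii) is an analogue of Newman's theorem on periodic transformations, whose proof also combines averaging with degree theory \cite{New31,Dre69}, and the Jacobian estimate is in the spirit of the barycenter method \cite{BCG95}. The passage from an intertwining operator to a change of variables in (iv) is related to \cite{Are02,LSW18}.

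\subsection{Structure of the paper}

Section~\ref{sec: prelim} fixes the notation. The forward problem and the DN map are treated in Section~\ref{sec: forward}. Steps (i) and (ii) are carried out in Sections~\ref{sec: linearization} and~\ref{sec: expectation}, and step (iii) in Section~\ref{sec: rigidity}. The main results are proved in Section~\ref{sec: inverse}.

\section{Preliminaries}\label{sec: prelim}

\subsection{Function spaces and elliptic operators}

Throughout, $M$ is either $\Omega$ with one admissible triple, or the disjoint union $\Omega_1\sqcup\Omega_2$ of two copies of $\Omega$, where $\Omega_j$ carries $(\rho_j,A_j,q_j)$. In the second case a function on $M$ is a pair of functions, and \emph{both copies always receive the same boundary values}. All functions are real valued. We set
\[
d\mu=\rho\,dx,\qquad\kappa=q/\rho,\qquad(v,w)=\int_Mvw\,d\mu,\qquad\cE(v,w)=\int_MA\nabla v\cdot\nabla w\,dx .
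\]
The space $V=H^1_0(M)$ carries the inner product $\cE$ and the norm $\|v\|=\cE(v,v)^{1/2}$. The Green operator $G\colon L^2(\mu)\to V$ is defined by $\cE(Gz,v)=(z,v)$ for all $v\in V$. For a Lipschitz function $g$ on $\partial\Omega$, let $Pg\in H^1(M)$ be the function with trace $g$ that is $\cE$-orthogonal to $V$.

The following facts are standard consequences of the maximum principle and the De Giorgi--Nash--Moser theory \cite[Chapter~8]{GT01}. They hold on each copy of $\Omega$.
\begin{enumerate}[(E1)]
\item $G$ is compact, symmetric and positive definite on $L^2(\mu)$, preserves order, and is bounded on $L^\infty$. If $z\in L^\infty$, then $Gz$ is continuous in $\Omega$, and $Gz>0$ if $0\leq z\not\equiv0$.
\item $P$ preserves order and $Pg\in C(\overline\Omega)$. If $0\leq g\not\equiv0$, then $Pg>0$ in $\Omega$.
\item For $\eps>0$ we have $(G+\eps)^{-1}=\eps^{-1}(I-J_\eps)$, where the resolvent $J_\eps=G(G+\eps)^{-1}$ preserves order and is a contraction on $L^1(\mu)$ and $L^\infty$. If $g\geq0$, then $J_\eps Pg\leq Pg$.
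\end{enumerate}
We put $h=Pf_0$. Thus $h>0$ in $M$, and $h$ is bounded below near every point of $\Gamma$.

\subsection{Lipschitz and conformal maps}

We use three classical results.
\begin{enumerate}[(G1)]
\item Let $\Psi$ be a locally Lipschitz map from an open subset of $\R^n$ to $\R^n$. For Borel functions $\varphi\geq0$ one has the area formula
\[
\int\varphi\,|\det D\Psi|\,dx=\int_{\R^n}\sum_{x\in\Psi^{-1}(p)}\varphi(x)\,dp .
\]
The set where $D\Psi$ exists and is invertible is a countable disjoint union of Borel sets on which $\Psi$ is injective \cite[3.2.2--3.2.5]{Fed69}.
\item An injective Borel map between standard Borel spaces has a Borel image and a Borel inverse \cite[Corollary~15.2]{Kec95}.
\item If $F$ is an injective, locally Lipschitz map from a domain in $\R^n$, $n\geq2$, to $\R^n$ and $DF^{\mathsf T}DF$ is a.e. a multiple of $I$, then $F$ is real analytic. This is Liouville's theorem for $1$-quasiconformal maps \cite{Geh62,Res67} when $n\geq3$, and Weyl's lemma when $n=2$.
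\end{enumerate}

\section{The forward problem}\label{sec: forward}

\subsection{Existence, uniqueness and comparison}

A \emph{boundary datum} is a bounded measurable function on $\partial\Omega\times(0,T)$ which is Lipschitz in $x$, uniformly in $t$. In this subsection we allow data of either sign, an initial value $u_0\in L^\infty(M)$, and a right hand side $\rho s$ with $s\in L^\infty(M\times(0,T))$. We write $u^m=|u|^{m-1}u$. As in \cite{BV15}, we formulate the equation with the Green operator.

\begin{definition}[Weak solutions]
A bounded measurable function $u$ on $M\times[0,T]$ is a \emph{solution} if for all $t\in[0,T]$
\begin{equation}\label{eq: weak}
G\Big(u(t)-u_0+\int_0^t(\kappa u-s)\,d\tau\Big)+\int_0^t(u^m-Pf)\,d\tau=0 .
\end{equation}
\end{definition}

This is the PME integrated in time. In particular, a bounded distributional solution with $u^m-Pf\in L^2(0,T;V)$ satisfies \eqref{eq: weak} after a change on a null set of times. Since $Gu$ is Lipschitz in $t$ and $G$ has dense range, every solution is weakly continuous in $L^2(\mu)$. We will use that if $z$ is weakly continuous and $Gz$ is Lipschitz in $L^2(\mu)$, then
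\begin{equation}\label{eq: chain}
\tfrac{d}{dt}(Gz,z)=2(\partial_tGz,z)\quad\text{a.e.}
\end{equation}
Indeed, $(Gz(t),z(t))-(Gz(t'),z(t'))=(Gz(t)-Gz(t'),z(t)+z(t'))$.

\begin{theorem}\label{thm: forward}
For all data as above there is a unique solution. Moreover:
\begin{enumerate}[(i)]
\item If $u,\tilde u$ are solutions with the same $\kappa$ and $f\leq\tilde f$, then
\begin{equation}\label{eq: comparison}
\int_M(u-\tilde u)_+(t)\,d\mu\leq\int_M(u_0-\tilde u_0)_+\,d\mu+\int_0^t\!\int_M(s-\tilde s)_+\,d\mu\,d\tau .
\end{equation}
\item If $s=0$ and $u_0,f\geq0$, then $0\leq u\leq\max(\|u_0\|_\infty,\|f\|_\infty^{1/m})$. In this case $u$ is nondecreasing in $u_0$ and $f$, and nonincreasing in $\kappa$.
\item If $u_{0,k}\to u_0$, $Pf_k\to Pf$ and $\kappa_k\to\kappa$ boundedly and a.e., then the solutions converge in $L^2(M\times(0,T))$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textit{Step 1: Approximate solutions.} Replace $G$ by $G+\eps$ in \eqref{eq: weak}. By (E3) this gives the ordinary differential equation
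\[
\partial_tu+\kappa u+\eps^{-1}(I-J_\eps)(u^m-Pf)=s,
\]
which has local bounded solutions by Picard iteration. Subtract two such equations and integrate over $\{u>\tilde u\}$. With $w=u^m-\tilde u^m$ we have $\int_{\{w>0\}}J_\eps w\,d\mu\leq\int w_+\,d\mu$ and $(I-J_\eps)P(f-\tilde f)\leq0$. Hence \eqref{eq: comparison} holds for the approximate solutions. Comparison with $\pm(C+t\|s\|_\infty)$, where $C$ is the constant in (ii), shows that they exist on $[0,T]$ and are bounded uniformly in $\eps$.

\textit{Step 2: Passing to the limit.} Let $u_k$ be uniformly bounded solutions of \eqref{eq: weak} with $G_k=G+\eps_k$ in place of $G$, where $0\leq\eps_k\to0$, and with data converging as in (iii). The functions $G_ku_k$ are uniformly Lipschitz in $t$. So along a subsequence $u_k(t)\weak u(t)$ for every $t$ and $u_k^m\weak w$ in $L^2$, and \eqref{eq: weak} holds with $w$ in place of $u^m$. As in \eqref{eq: chain},
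\[
\int_0^T(u_k^m,u_k)\,dt=\int_0^T\big(Pf_k+G_k(s-\kappa_ku_k),u_k\big)\,dt-\tfrac12(G_ku_k,u_k)\Big|_0^T .
\]
Since $G$ is compact, the right hand side converges to the same expression for $u$, which equals $\int_0^T(w,u)\,dt$. Therefore $\int_0^T(u_k^m-u^m,u_k-u)\,dt\to0$. It follows that $u_k\to u$ in $L^2$ and $w=u^m$. This proves existence, and \eqref{eq: comparison} for solutions obtained along a common sequence $\eps_k$.

\textit{Step 3: Uniqueness.} If $\kappa=0$, then \eqref{eq: chain} shows that $(Gz,z)$ is nonincreasing for the difference $z$ of two solutions with the same data. So the solution is unique, and \eqref{eq: comparison} holds for all solutions with $\kappa=0$. For general $\kappa$ we regard $-\kappa u$ as part of the source. Then \eqref{eq: comparison} gives $\|z(t)\|_{L^1}\leq\|\kappa\|_\infty\int_0^t\|z\|_{L^1}\,d\tau$, and hence $z=0$.

Now (i) and (iii) follow from Step 2, and (ii) follows from (i). For the dependence on $\kappa$, note that a solution $\tilde u\geq0$ with absorption $\tilde\kappa\leq\kappa$ solves the equation with absorption $\kappa$ and source $(\kappa-\tilde\kappa)\tilde u\geq0$.
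\end{proof}

From now on $s=0$ and all data are nonnegative.

\subsection{DN maps}\label{subsec: DN}

Let $M=\Omega$, $u_0=0$, and let $g$ be Lipschitz on $\partial\Omega$ with an extension $\tilde g\in H^1(\Omega)$. By \eqref{eq: weak}, the flux up to time $t$,
\[
\mathcal Q(t)=\cE\Big(\int_0^tu^m\,d\tau,\tilde g\Big)+\Big(u(t)+\kappa\int_0^tu\,d\tau,\tilde g\Big),
\]
does not depend on the extension. We define $\langle\Lambda f,g\rangle$ as the distributional derivative of $\mathcal Q$. Choosing $\tilde g=Pg$ gives
\begin{equation}\label{eq: flux}
\mathcal Q(t)=\int_0^t\cE(Pf,Pg)\,d\tau+\Big(u(t)+\kappa\int_0^tu\,d\tau,Pg\Big).
\end{equation}
So $\mathcal Q$ is continuous and $\mathcal Q(0)=0$. If $f$ is replaced by $\lambda f$, then the first term is multiplied by $\lambda$ and the second is $O(\lambda^{1/m})$. Letting $\lambda\to\infty$ we obtain:

\begin{lemma}\label{lem: split}
If $\langle\Lambda_1f,g\rangle=\langle\Lambda_2f,g\rangle$ for all $f\in X(f_0)$, then for all such $f$ each of the two terms in \eqref{eq: flux} is the same for both triples.
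\end{lemma}

\begin{remark}
By Theorem~\ref{thm: forward}(iii), our results remain true if the step functions in the definition of $X(f_0)$ are replaced by smooth functions with compact support in $(0,T)$.
\end{remark}

\subsection{Monotone solutions}

A \emph{ramp} is a datum $f=f_0\ell$ on $[0,\infty)$, where $\ell$ is affine in $x$, strictly positive on $\overline\Omega$, and a nondecreasing step function of $t$ with finitely many steps. Let $f_\infty$ be its final value. The \emph{ramp solution} $U$ is the solution on $[0,\infty)$ with datum $f$, with $U(0)=0$ and with $\kappa$ replaced by $0$.

By comparison $U(t+\eta)\geq U(t)$ for $\eta>0$. Being monotone and weakly continuous, $U$ is continuous in $L^1$. Since $(Pf_\infty)^{1/m}$ is a stationary solution and $\int_0^tU^m\,d\tau=\int_0^tPf\,d\tau-GU(t)$, we have
\begin{equation}\label{eq: ramp}
Pf_\infty-\frac Ct\leq\frac1t\int_0^tU^m\,d\tau\leq U(t)^m\leq Pf_\infty .
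\end{equation}

\section{Linearization at the zero state}\label{sec: linearization}

\subsection{A degenerate linear equation}

A \emph{weight} is a bounded measurable function $a\geq0$ on $M\times[0,\infty)$ such that $t\mapsto a(t)$ is nondecreasing and continuous in $L^1$. The example to keep in mind is $a=mU^{m-1}$. We set
\[
b_t(\varphi)=\int_M\frac{\varphi^2}{a(t)}\,d\mu\in[0,\infty],
\]
with $0/0=0$ and $c/0=\infty$ for $c>0$. Then $b_t$ is nonincreasing in $t$. We write $b_t(\varphi,\psi)$ for the associated bilinear form. For an interval $I\subset[0,\infty)$, let $\cX(I)\subset L^2(M\times I)$ be the Hilbert space with squared norm $\int_Ib_t(\varphi(t))\,dt$.

Extend $\varphi\in\cX(I)$ by zero and put $\varphi^\eta(t)=\varphi(t-\eta)$ for $\eta>0$. By monotonicity the norm of $\varphi^\eta$ in $\cX(I)$ is at most that of $\varphi$. As $\varphi^\eta\to\varphi$ in $L^2$, we get first weak and then strong convergence
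\begin{equation}\label{eq: delay}
\varphi^\eta\to\varphi\quad\text{in }\cX(I)\text{ as }\eta\to0 .
\end{equation}

\begin{definition}
An \emph{$a$-solution} on a closed interval $I$ is a function $y\in L^\infty(I;V)$ with $\dot y=\partial_ty\in\cX(I)$ such that
\begin{equation}\label{eq: linear}
b_t(\dot y,\varphi)+\cE(y,\varphi)=0\quad\text{for a.e. }t\in I,
\end{equation}
for every $\varphi\in L^2(I;V)\cap\cX(I)$.
\end{definition}

Formally $y=Gz$, where $\rho\partial_tz=\Div(A\nabla(az))$. The $a$-solutions form a vector space. They are continuous in $L^2$, and hence weakly continuous in $V$.

\begin{lemma}[Energy inequality]\label{lem: energy}
If $y$ is an $a$-solution on $[t_0,t_1]$, then
\[
\|y(t_1)\|^2+2\int_{t_0}^{t_1}b_t(\dot y)\,dt\leq\|y(t_0)\|^2 .
\]
\end{lemma}

\begin{proof}
Set $y(t)=y(t_0)$ for $t<t_0$ and $D_\eta y(t)=(y(t)-y(t-\eta))/\eta$. This is an average of delays of $\dot y$, so $D_\eta y\to\dot y$ in $\cX$ by \eqref{eq: delay}. We test \eqref{eq: linear} with $D_\eta y$. Since $2\eta\,\cE(y,D_\eta y)\geq\|y(t)\|^2-\|y(t-\eta)\|^2$, we find
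\[
\frac1\eta\int_{t_1-\eta}^{t_1}\|y\|^2\,dt+2\int_{t_0}^{t_1}b_t(\dot y,D_\eta y)\,dt\leq\|y(t_0)\|^2 .
\]
Now let $\eta\to0$ and use the weak continuity of $y$.
\end{proof}

\begin{lemma}[Backward uniqueness]\label{lem: backward}
Let $\cK\subset V$ be a closed subspace, $\tau>0$ and $\psi_\tau\in\cK\setminus\{0\}$. Then there is $\psi_0\in\cK\setminus\{0\}$ such that $\cE(y(\tau),\psi_\tau)=\cE(y(0),\psi_0)$ for every $\cK$-valued $a$-solution $y$ on $[0,\tau]$.
\end{lemma}

\begin{proof}
Write $\cX=\cX([0,\tau])$. We call $\psi\in L^\infty(0,\tau;\cK)$ an \emph{adjoint solution} for $(\cK,a)$ if $\dot\psi\in\cX\cap L^2_{\rm loc}([0,\tau);V)$ and
\begin{equation}\label{eq: adjoint}
b_t(\dot\psi,\varphi)=\cE(\psi,\varphi)\quad\text{a.e., for every }\varphi\in L^2(0,\tau;\cK)\cap\cX .
\end{equation}

\textit{Step 1: Logarithmic convexity.} Let $\psi$ be an adjoint solution and $e=\|\psi\|^2$. Testing with $\dot\psi$ on compact subintervals of $[0,\tau)$ gives $e'=2\cE(\psi,\dot\psi)=2\beta$, where $\beta(t)=b_t(\dot\psi(t))\geq0$. Testing with a delay of $\dot\psi$ and using $b_t\leq b_{t-\eta}$ gives
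\[
2\cE(\psi(t),\dot\psi(t-\eta))=2b_t(\dot\psi(t),\dot\psi(t-\eta))\leq\beta(t)+\beta(t-\eta).
\]
After subtracting $2\beta(t-\eta)$ this reads
\[
2\cE(\psi(t)-\psi(t-\eta),\dot\psi(t-\eta))\leq\beta(t)-\beta(t-\eta).
\]
We divide by $\eta$ and let $\eta\to0$. Thus $e''\geq4\|\dot\psi\|^2$ in the sense of distributions. Since $(e')^2\leq4e\|\dot\psi\|^2$, the function $\log(e+c)$ is convex on $[0,\tau)$ for each $c>0$. Letting $c\to0$, we see that $\psi(0)=0$ implies $\psi=0$ on $[0,\tau)$. By continuity in $L^2$ it also implies $\psi(\tau)=0$.

\textit{Step 2: Existence.} Let $\cK_N$ be increasing finite dimensional subspaces with dense union in $\cK$, and let $\eps>0$. For $(\cK_N,a+\eps)$, equation \eqref{eq: adjoint} is a linear system of ODEs with bounded measurable coefficients. We solve it with the projection of $\psi_\tau$ onto $\cK_N$ as final value. By Step 1 the function $e$ is convex and nondecreasing, and
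\begin{equation}\label{eq: adjoint bounds}
\|\psi(t)\|^2+2\int_t^\tau\!\int_M\frac{\dot\psi^2}{a+\eps}\,d\mu\,dt'\leq\|\psi_\tau\|^2,\qquad
4\int_0^t\|\dot\psi\|^2\,dt'\leq\frac{\|\psi_\tau\|^2}{\tau-t}.
\end{equation}
A weak limit as $N\to\infty$ is an adjoint solution $\psi^{(\eps)}$ for $(\cK,a+\eps)$ with final value $\psi_\tau$ and the same bounds. Along a sequence $\eps\to0$ we have $\psi^{(\eps)}\weak\psi$ in the corresponding spaces, and $\dot\psi^{(\eps)}/\sqrt{a+\eps}\weak\xi$ in $L^2$. Then $\dot\psi=\sqrt a\,\xi\in\cX$. For $\varphi\in\cX$, dominated convergence gives $\varphi/\sqrt{a+\eps}\to\varphi/\sqrt a$ in $L^2$. Hence $\psi$ is an adjoint solution for $(\cK,a)$ with $\psi(\tau)=\psi_\tau$.

By Step 1, $\psi_0=\psi(0)\neq0$. As $\psi$ is weakly continuous and $\|\psi(t)\|\leq\|\psi_\tau\|$, it is strongly continuous in $V$ also at $t=\tau$.

\textit{Step 3: Duality.} The function $p=\cE(y,\psi)$ is continuous on $[0,\tau]$. Since $D_\eta y$ is a test function for \eqref{eq: adjoint}, we have
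\[
D_\eta p=b_t(\dot\psi,D_\eta y)+\cE(y(\cdot-\eta),D_\eta\psi)\to b_t(\dot\psi,\dot y)+\cE(y,\dot\psi)
\]
in $L^1_{\rm loc}(0,\tau)$. The limit vanishes by \eqref{eq: linear}. So $p$ is constant.
\end{proof}

We call a closed subspace $\cK\subset V$ \emph{$a$-invariant} if the initial values of the $\cK$-valued $a$-solutions on $[0,\infty)$ are dense in $\cK$.

\begin{proposition}\label{prop: contraction}
Let $\cK$ be $a$-invariant and let $\Pi$ be the orthogonal projection of $V$ onto $\cK$. Then $b_\tau(\Pi\varphi)\leq b_\tau(\varphi)$ for all $\varphi\in V$ and $\tau\geq0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem: backward}, the values at time $\tau$ of the $\cK$-valued $a$-solutions are dense in $\cK$. By Lemma~\ref{lem: energy} we may pass to limits. So every $y_0\in\cK$ is the initial value of a $\cK$-valued $a$-solution $y$ on $[\tau,\infty)$.

Let $b_\tau(\varphi)<\infty$, $\tau'>\tau$ and $\eps>0$. Choose $y_0\in\cK$ such that
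\[
\cE(y_0,k)=\int_M\frac{k\,\Pi\varphi}{a(\tau')+\eps}\,d\mu\quad\text{for all }k\in\cK,
\]
and put $B=\cE(y_0,\Pi\varphi)=\cE(y_0,\varphi)$. Then $\cE(y_0,k)^2\leq B\,b_{\tau'}(k)$ for $k\in\cK$ with $b_{\tau'}(k)<\infty$. For $0<\eta<\tau'-\tau$ let $R=\int_\tau^{\tau+\eta}b_t(\dot y)\,dt$. By the Cauchy--Schwarz inequality, $b_{\tau'}(y_0-y(\tau+\eta))\leq\eta R$. So Lemma~\ref{lem: energy} gives
\[
R\leq\tfrac12\big(\|y_0\|^2-\|y(\tau+\eta)\|^2\big)\leq\cE(y_0,y_0-y(\tau+\eta))\leq(B\eta R)^{1/2},
\]
that is, $R\leq B\eta$. Testing \eqref{eq: linear} with $\varphi$, we obtain
\[
\frac1\eta\int_\tau^{\tau+\eta}\cE(y,\varphi)\,dt\leq\big(R/\eta\big)^{1/2}b_\tau(\varphi)^{1/2}\leq B^{1/2}b_\tau(\varphi)^{1/2}.
\]
The left hand side tends to $B$ as $\eta\to0$. Hence $\int_M(\Pi\varphi)^2(a(\tau')+\eps)^{-1}d\mu=B\leq b_\tau(\varphi)$. Finally let $\eps\to0$ and $\tau'\to\tau$, and use Fatou's lemma.
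\end{proof}

\subsection{Asymptotic analysis}

Fix a ramp $f$ with ramp solution $U$, put $a=mU^{m-1}$, and let $0\leq u_0\in L^\infty(M)$. For $0<\delta<1$ we set $\eps=\delta^{m-1}$. Let $U_\delta$ and $U_\delta^0$ be the solutions on $[0,\infty)$ with datum $f$, absorption $\eps\kappa$, and initial values $\delta u_0$ and $0$, respectively. By Theorem~\ref{thm: forward},
\begin{equation}\label{eq: z}
z_\delta=\frac{U_\delta-U_\delta^0}{\delta}\geq0,\qquad\int_Mz_\delta(t)\,d\mu\leq\int_Mu_0\,d\mu .
\end{equation}

\begin{lemma}\label{lem: linearization}
There is an $a$-solution $y$ on $[0,\infty)$ with $y(0)=Gu_0$ such that, along a sequence $\delta\to0$, we have $Gz_\delta(t)\weak y(t)$ in $V$ for all $t$, with a uniform bound, and
\begin{equation}\label{eq: z limit}
\int_0^\infty(z_\delta,\varphi^\eta)\,dt\to-\int_0^\infty b_t(\dot y,\varphi^\eta)\,dt
\end{equation}
for all $\eta>0$ and all $\varphi\in\cX([0,\infty))$ with bounded support in time.
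\end{lemma}

\begin{proof}
Put $y_\delta=Gz_\delta$ and $a_\delta=m\int_0^1(U_\delta^0+\theta\delta z_\delta)^{m-1}d\theta$. Then
\[
\dot y_\delta=-a_\delta z_\delta-\eps G(\kappa z_\delta),\qquad0\leq G(\kappa z_\delta)\leq\|\kappa\|_\infty\,y_\delta .
\]
By \eqref{eq: chain} and $z_\delta\geq0$,
\[
\|y_\delta(t)\|^2+2\int_0^t(a_\delta z_\delta,z_\delta)\,d\tau\leq\|Gu_0\|^2 .
\]
By Theorem~\ref{thm: forward}(iii) and a diagonal argument, we find a sequence along which $a_\delta\to a$ boundedly and a.e., and $\sqrt{a_\delta}\,z_\delta\weak\xi$ in $L^2$. Then $y_\delta(t)\weak y(t)=Gu_0-\int_0^t\sqrt a\,\xi\,d\tau$ in $V$ for every $t$, and $\dot y\in\cX([0,\infty))$.

We also need a lower bound for $a_\delta$. With $c=\eps\|\kappa\|_\infty$ and $\theta(t)=\int_0^te^{-(m-1)c\tau}d\tau\leq t$, the function $e^{-ct}U(\theta(t))$ is the solution with zero initial value, absorption $c$ and datum $e^{-mct}f(\theta(t))\leq f(t)$. So it lies below $U_\delta^0$. Given $0<\eta<\tau$, it follows that $a_\delta(t)\geq a(t-\eta)/2$ on $[\eta,\tau]$ for all small $\delta$. By dominated convergence $\varphi^\eta/\sqrt{a_\delta}\to\varphi^\eta/\sqrt a$ in $L^2$, which proves \eqref{eq: z limit}.

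If in addition $\varphi\in L^2(0,\infty;V)$, then $(z_\delta,\varphi^\eta)=\cE(y_\delta,\varphi^\eta)$. Hence
\[
\int_0^\infty\big(b_t(\dot y,\varphi^\eta)+\cE(y,\varphi^\eta)\big)\,dt=0 .
\]
By \eqref{eq: delay} we may let $\eta\to0$. Multiplying $\varphi$ by indicator functions of sets of times gives \eqref{eq: linear}.
\end{proof}

\subsection{Reachable states}

We introduce two sets of functions on $M$:
\begin{align*}
\cS_0&=\{U(t)\,;\ U\text{ is a ramp solution},\ t\geq0\},\\
\cS_1&=\{u(t)\,;\ u\text{ solves \eqref{eq: PME} with }f\in X(f_0),\ 0\leq t<T\}.
\end{align*}
For $i=0,1$ let $\cK_i$ be the closed linear span of $G\cS_i$ in $V$.

\begin{proposition}\label{prop: invariant}
We have $\cK_0\subset\cK_1$, and both spaces are $mU^{m-1}$-invariant for every ramp solution $U$.
\end{proposition}

\begin{proof}
Let $f$ be the ramp of $U$. Take $u_0=u(t_1)\in\cS_1$, and after time $t_1$ replace the datum of $u$ by $\delta^{-m}f((t-t_1)/\eps)$. The new datum belongs to $X(f_0)$. By scaling and uniqueness, the new solution $u_\delta$ satisfies
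\begin{equation}\label{eq: scaling}
u_\delta(t_1+\eps t)=\delta^{-1}U_\delta(t)\quad\text{for }0\leq t<(T-t_1)/\eps .
\end{equation}
If the datum is zero before $t_1$, we obtain $\delta^{-1}U_\delta^0(t)$ instead. So for fixed $t$ and small $\delta$ both $GU_\delta(t)$ and $GU_\delta^0(t)$ lie in $\cK_1$. Thus the function $y$ of Lemma~\ref{lem: linearization} takes values in $\cK_1$, which proves the invariance of $\cK_1$. Since $U_\delta^0\to U$ and $U$ is continuous in time, also $GU(t)\in\cK_1$.

Now let $u_0=\widetilde U(t_1)\in\cS_0$, where $\widetilde U$ has the ramp $\tilde f$, and apply Lemma~\ref{lem: linearization} with $\kappa=0$. The ramp $\delta^m\tilde f(\eps t)$ produces the state $\delta u_0$ at time $t_1/\eps$. If we continue it by $f$, we still have a ramp when $\delta$ is small. So $U_\delta(t)$ and $U_\delta^0(t)=U(t)$ belong to $\cS_0$, and $y$ takes values in $\cK_0$.
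\end{proof}

\section{A conditional expectation}\label{sec: expectation}

We now divide by $h$, as in Doob's transform. When $f_0=1$ we have $h=1$ and nothing changes. Put
\[
\alpha=1-\frac1m,\qquad w=h^{1+1/m}\rho,\qquad d\sigma=w\,dx,\qquad Q=\frac{h^\alpha}{\rho}A .
\]
Then $\sigma$ is a finite measure, $Q$ is bounded and $wQ=h^2A$. Let $\cF$ be the $\sigma$-algebra on $M$ generated by the null sets and the functions $U^m/h$, $U\in\cS_0$. Let $E$ be the conditional expectation onto $\cF$ with respect to $\sigma$. Finally, set
\[
W=\{\varphi\in L^2(\sigma)\,;\ h\varphi\in V\}\supset C_c^\infty(M).
\]

By \eqref{eq: ramp} and linearity, $P(f_0\ell)/h$ is bounded and $\cF$-measurable for every affine function $\ell$. By \eqref{eq: weak} the same holds for $GU/h$ when $U\in\cS_0$. Hence
\begin{equation}\label{eq: K0 measurable}
k/h\ \text{ is $\cF$-measurable for every }k\in\cK_0 .
\end{equation}
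For the constant ramp $f=f_0$ we put $g_0=GU(1)/h$. By \eqref{eq: weak} and monotonicity, $U(1)$ cannot vanish identically on a component of $M$. So $g_0$ is continuous and $0<g_0\leq1$, by (E1) and \eqref{eq: weak}.

\begin{proposition}\label{prop: expectation}
For $i=0,1$ let $\Pi_i$ be the orthogonal projection of $V$ onto $\cK_i$. The map $E_i\varphi=h^{-1}\Pi_i(h\varphi)$ sends $W$ into $W$. It extends to an orthogonal projection of $L^2(\sigma)$ which commutes with multiplication by bounded $\cF$-measurable functions. Moreover, $E_0=E$.
\end{proposition}

\begin{proof}
Let $U$ be a ramp solution, $\tau>0$ and $r=U(\tau)^m/h\in L^\infty$. Propositions~\ref{prop: contraction} and~\ref{prop: invariant} show that
\begin{equation}\label{eq: weighted contraction}
\int_M(E_i\varphi)^2r^{-\alpha}\,d\sigma\leq\int_M\varphi^2r^{-\alpha}\,d\sigma\quad\text{for }\varphi\in W .
\end{equation}

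First take the ramp $f_0$. By \eqref{eq: ramp} we have $r\leq1$, and $r\to1$ locally uniformly as $\tau\to\infty$. Hence $\|E_i\varphi\|_{L^2(\sigma)}\leq\|\varphi\|_{L^2(\sigma)}$ if $\varphi\in W$ has compact support. For general $\varphi\in W$ choose $v_k\in C_c^\infty(M)$ converging to $h\varphi$ in $V$ and a.e., and define $h\varphi_k=\max(-|v_k|,\min(h\varphi,|v_k|))$. Then $\varphi_k$ has compact support, $|\varphi_k|\leq|\varphi|$ and $h\varphi_k\weak h\varphi$ in $V$. So the inequality holds on $W$ by lower semicontinuity. Thus $E_i$ extends to an idempotent contraction of $L^2(\sigma)$, which is an orthogonal projection.

Now take any ramp. The function $\int_0^\tau U^m\,dt$ is continuous by \eqref{eq: weak}, so the set $O$ where it is positive is open. By \eqref{eq: ramp}, $r$ is locally bounded below on $O$. By the continuity of $U$ in time, $r=0$ a.e. outside $O$. Hence $C_c^\infty(O)$ is dense in the space of all $\varphi$ with $\int\varphi^2r^{-\alpha}d\sigma<\infty$, and \eqref{eq: weighted contraction} extends to all $\varphi\in L^2(\sigma)$ by Fatou's lemma.

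Let $k$ be in the range of $E_i$. The functional
\[
\varphi\mapsto\int_M\big((\varphi-k)^2+\varphi^2r^{-\alpha}\big)\,d\sigma
\]
does not increase when $\varphi$ is replaced by $E_i\varphi$. So its unique minimizer $kr^\alpha/(1+r^\alpha)$ is in the range of $E_i$. Since multiplication operators are symmetric, $E_i$ commutes with $r^\alpha/(1+r^\alpha)$. The bounded functions commuting with $E_i$ form an algebra which contains the constants and is closed under bounded a.e. convergence. By the monotone class theorem it contains $L^\infty(\cF)$.

The range of $E_0$ lies in $L^2(\cF)$ by \eqref{eq: K0 measurable}. It contains $g_0$, and therefore the dense subspace $g_0L^\infty(\cF)$. Hence $E_0=E$.
\end{proof}

Next we show that $E$ does not increase gradients. We write $\langle\xi,\xi'\rangle_Q=Q\xi\cdot\xi'$ and
\begin{gather*}
\cD(\varphi,\psi)=\int_M\langle\nabla\varphi,\nabla\psi\rangle_Q\,d\sigma=\int_Mh^2A\nabla\varphi\cdot\nabla\psi\,dx,\\
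\cB=\{\varphi\in L^\infty\cap H^1_{\rm loc}(M)\,;\ \cD(\varphi,\varphi)<\infty\},\qquad\cB_0=W\cap L^\infty .
\end{gather*}
If $\varphi,\psi\in\cB$ have compact support, then
\[
\cE(h\varphi,h\psi)=\cD(\varphi,\psi)+\cE(h,h\varphi\psi)=\cD(\varphi,\psi).
\]
By density, $\cE(h\varphi,h\psi)=\cD(\varphi,\psi)$ on $W$. By truncation and weak compactness, $\cB_0$ consists exactly of the a.e. limits of sequences of compactly supported functions in $\cB$ with bounded sup norms and bounded $\cD$-energies. So $\cB_0$ is an ideal of the algebra $\cB$, and it is stable under composition with Lipschitz functions vanishing at zero. By Proposition~\ref{prop: expectation},
\begin{equation}\label{eq: D symmetric}
E\cB_0\subset\cB_0,\qquad\cD(E\varphi,\psi)=\cD(\varphi,E\psi)\quad\text{for }\varphi,\psi\in\cB_0 .
\end{equation}

\begin{proposition}\label{prop: gradient}
The following statements hold.
\begin{enumerate}[(i)]
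\item If $g,g'\in\cB$ are $\cF$-measurable, then so is $\langle\nabla g,\nabla g'\rangle_Q$.
\item If $\varphi\in\cB$, then $E\varphi\in\cB$ and $|\nabla E\varphi|_Q\leq E|\nabla\varphi|_Q$ a.e.
\item Let $M=\Omega$ and let $\varphi$ be locally Lipschitz on $\R^n$. If we set $E\varphi=\varphi$ outside $\Omega$, then $E\varphi$ is locally Lipschitz on $\cO$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\varphi,\chi,g\in\cB_0$ with $g$ being $\cF$-measurable. By the product rule,
\[
2\int_M\chi\langle\nabla\varphi,\nabla g\rangle_Q\,d\sigma=\cD(\varphi,\chi g)+\cD(\varphi\chi,g)-\cD(\varphi g,\chi).
\]
By \eqref{eq: D symmetric}, each term on the right has the same value for the pair $(E\varphi,\chi)$ as for the pair $(\varphi,E\chi)$. For the middle term both values equal $\cD(E\varphi\,E\chi,g)$. Since $\chi$ is arbitrary,
\[
\langle\nabla E\varphi,\nabla g\rangle_Q=E\langle\nabla\varphi,\nabla g\rangle_Q .
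\]
This gives (i) on $\cB_0$. With $g=E\varphi$ it then gives $|\nabla g|_Q^2\leq|\nabla g|_Q\,E|\nabla\varphi|_Q$, which is (ii) on $\cB_0$. To pass to $\cB$, multiply by the $\cF$-measurable cutoffs $\min(1,kg_0)\in\cB_0$. They equal one on the open sets $\{kg_0>1\}\in\cF$, which exhaust $M$.

For (iii) we may assume that $\varphi$ is globally Lipschitz. The map $Y=P(f_0x)/h\colon\Omega\to\R^n$ is bounded and $\cF$-measurable, and the components of $Y-x$ lie in $\cB_0$. Approximating $Y-x$ by compactly supported maps as above, we see that $\varphi(Y)-\varphi\in\cB_0$. Therefore
\[
E\varphi-\varphi=(I-E)(\varphi(Y)-\varphi)\in\cB_0 .
\]
On the intersection of $\Omega$ with a compact subset of $\cO$, the function $h$ is bounded below. Hence the zero extension of $E\varphi-\varphi$ lies in $H^1_{\rm loc}(\cO)$, and by (ii) its gradient is locally bounded.
\end{proof}

\section{Rigidity of the conditional expectation}\label{sec: rigidity}

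The following theorem takes the place of the UCP.

\begin{theorem}\label{thm: rigidity}
Let $M=\Omega$ and let $A$ be conformally continuous. Then every measurable subset of $\Omega$ belongs to $\cF$.
\end{theorem}

We apply $E$ to maps componentwise, and we use the continuous representatives on $\cO$ given by Proposition~\ref{prop: gradient}(iii). Let
\[
\cN=\{x\in\Omega\,;\ E(|x|^2)>|Ex|^2\}\in\cF
\]
be the set where the position has positive conditional variance. On $\Omega\setminus\cN$ we have $Ex=x$ a.e. So all measurable subsets of $\Omega\setminus\cN$ belong to $\cF$, and $E\varphi=\varphi$ a.e. there. We must show that $|\cN|=0$.

\subsection{A volume estimate}

Put $\omega=w\sqrt{\det Q}$. The operator norm of a matrix is denoted by $|\cdot|$.

\begin{lemma}\label{lem: volume}
Let $\iota\colon\R^n\to\R^n$ be Lipschitz and $\Psi=E\iota$. Let $S\in\cF$ be relatively compact in $\cO$, with $|S\setminus\cN|=0$ and $0<\omega_-\leq\omega\leq\omega_+$ on $S$. Then
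\[
|\Psi(S)|\leq\theta_0\int_S|D\iota\,\widehat A^{1/2}|^n\,dx,\qquad\text{where }\theta_0=\frac{\omega_+}{\omega_++\omega_-}<1 .
\]
\end{lemma}

\begin{proof}
Since $\Psi$ maps null sets to null sets, we may assume that $S$ and all coefficients are Borel. Let $J=|\det D\Psi|\sqrt{\det Q}$, with $J=0$ where $\Psi$ is not differentiable. Then $J^2$ is the determinant of the matrix $(\langle\nabla\Psi_i,\nabla\Psi_k\rangle_Q)$. So $J$ and $Z=S\cap\{J>0\}$ are $\cF$-measurable. By (G1), $|\Psi(S\setminus Z)|=0$.

Let $\lambda=|D\iota\,Q^{1/2}|$. Proposition~\ref{prop: gradient}(ii) gives $|\nabla(\xi\cdot\Psi)|_Q\leq|\xi|E\lambda$ for all $\xi\in\R^n$. With Jensen's inequality we get
\begin{equation}\label{eq: Jacobian}
J\leq(E\lambda)^n\leq E(\lambda^n)\quad\text{a.e.}
\end{equation}

Next we compute $E$ on $Z$. As $L^2(\cF)$ is separable, $\cF$ is generated by the null sets and one Borel map $\pi\colon\Omega\to\R^{\mathbb N}$. We include $\Psi$, $J$ and $\one_Z$ among its components. For $x\in Z$ put
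\[
[x]=\pi^{-1}(\pi(x))\subset Z\cap\Psi^{-1}(\Psi(x)),\qquad\Sigma\varphi(x)=\sum_{x'\in[x]}\varphi(x').
\]
By (G1), $[x]$ is finite for a.e. $x\in Z$. Also $Z$ is a countable disjoint union of Borel sets on which $\pi$ is injective. So by (G2), $\Sigma\varphi$ is a Borel function of $\pi$ whenever $\varphi\geq0$ is Borel. The area formula shows that $\int_Z\psi\,\Sigma\varphi\,|\det D\Psi|\,dx$ is symmetric in $\varphi,\psi\geq0$. On $Z$ we have $d\sigma=\omega J^{-1}|\det D\Psi|\,dx$. Hence, if $g\geq0$ is a Borel function of $\pi$,
\[
\int_Zg\,\frac{\Sigma(\varphi\omega)}{\Sigma\omega}\,d\sigma
=\int_Z\varphi\omega\,\Sigma\Big(\frac{g\omega}{J\,\Sigma\omega}\Big)|\det D\Psi|\,dx=\int_Zg\varphi\,d\sigma .
\]
This means that $E\varphi=\Sigma(\varphi\omega)/\Sigma\omega$ a.e. on $Z$.

The conditional variance is positive a.e. on $Z$, so $[x]$ has at least two points for a.e. $x\in Z$. Every weight $\omega(x')/\Sigma\omega(x)$ in the formula for $E$ is then at most $\theta_0$. Since $J$ is constant on $[x]$, \eqref{eq: Jacobian} yields
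\[
1\leq\theta_0\sum_{x'\in Z\cap\Psi^{-1}(p)}\frac{\lambda(x')^n}{J(x')}\quad\text{for a.e. }p\in\Psi(Z).
\]
Integrating over $p$ gives $|\Psi(Z)|\leq\theta_0\int_Z\lambda^n(\det Q)^{-1/2}dx$. The integrand equals $|D\iota\,\widehat A^{1/2}|^n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: rigidity}}

Let $\cT$ be the set of points of $\cO$ all of whose neighborhoods meet $\cO\setminus\cN$ in positive measure. It is closed in $\cO$, it differs from $\cO\setminus\cN$ by a null set, and it contains $\cO\setminus\Omega$. By continuity, $E\varphi=\varphi$ at every point of $\cT$ when $\varphi$ is locally Lipschitz.

\begin{claim}\label{claim: thin}
Every $x_*\in\cT\cap\overline\Omega$ has a neighborhood $O$ with $\int_{O\setminus\cT}|x-x_*|^{-2n}\,dx<\infty$.
\end{claim}

The claim implies the theorem. Indeed, let $B'\subset\cO$ be a ball centered on $\Gamma$. The open set $\Omega\cup B'$ is connected and meets $\cT$. If it were not contained in $\cT$, we could find an open ball disjoint from $\cT$ which has a point $x_*\in\cT\cap\overline\Omega$ on its boundary. This contradicts the claim. Hence $\Omega\subset\cT$ and $|\cN|=0$.

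\begin{proof}[Proof of Claim~\ref{claim: thin}]
After a volume preserving linear change of coordinates we may assume that $\widehat A(x_*)=I$. Take a ball $B=B_R(x_*)\Subset\cO$ and bounds $\omega_\pm$ for $\omega$ on $B\cap\Omega$. By conformal continuity we can decrease $R$ so that
\begin{equation}\label{eq: theta}
\theta=\theta_0\sup_{B\cap\Omega}|\widehat A|^{n/2}<1 .
\end{equation}

\textit{Step 1: Localization.} For $z\in\cT\cap B$ consider the functions $d_{z,k}=k^{-1}\log E(e^{k|\cdot-z|})$. They are $\cF$-measurable on $\Omega$, vanish at $z$, and increase with $k$ by Jensen's inequality. By Proposition~\ref{prop: gradient}(ii), $|\nabla d_{z,k}|_Q\leq\|Q\|_\infty^{1/2}$ in $\Omega$. So they are locally Lipschitz on $\cO$, uniformly in $k$ and $z$. Let $d_z$ be their limit. For all $k$ we have
\[
\int_\Omega e^{k(|x-z|-d_z)}\,d\sigma=\int_\Omega e^{k(d_{z,k}-d_z)}\,d\sigma\leq\sigma(\Omega).
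\]
Hence there is $L\geq1$, independent of $z$, such that
\begin{equation}\label{eq: distance}
d_z(x)\geq|x-z|\ \text{ on }\cO,\qquad d_z(x)\leq L|x-z|\ \text{ on }B .
\end{equation}
If $\varphi$ is Lipschitz, then $|\varphi(x)-\varphi(z)|$ is at most the maximum of $|\varphi-\varphi(z)|$ over the closed ball of radius $d_z(x)$ about $z$. This bound is a continuous function of $d_z$, so it survives an application of $E$. Therefore
\begin{equation}\label{eq: local}
|E\varphi(x)-\varphi(z)|\leq\max_{|x'-z|\leq L|x-z|}|\varphi(x')-\varphi(z)|\quad\text{for }x\in B,\ z\in\cT\cap B .
\end{equation}

\textit{Step 2: The averaged inversion.} Let $y\in\cT\cap B_{R/2}(x_*)$ be a Lebesgue density point of $\cT$. Put
\[
\iota(x)=\frac{x-y}{|x-y|^2},\qquad D=\{x\in\cO\,;\ 0<d_y(x)<R/2\},\qquad r=\frac R{4L}.
\]
By \eqref{eq: distance}, $\overline{B_r(y)}\setminus\{y\}\subset D\subset B$ and $|\iota|\leq L/d_y$ on $D$. For $s>0$ let $\iota_s$ be a Lipschitz map equal to $\iota$ outside $B_{s/L}(y)$, and define $\Psi=E\iota_s$ on $D\cap\{d_y>s\}$. On this set $\iota_s=\iota$, and its intersection with $\Omega$ belongs to $\cF$. So $\Psi$ is a well defined, locally Lipschitz map on $D$. It satisfies
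\begin{equation}\label{eq: Psi bound}
|\Psi(x)|\leq\frac L{d_y(x)}\leq\frac L{|x-y|},\qquad\Psi=\iota\ \text{ on }D\cap\cT .
\end{equation}
Since $y$ is a density point, for $x\to y$ there are $z\in\cT$ with $|x-z|=o(|x-y|)$. We apply \eqref{eq: local} to $\iota_s$, with $s$ small depending on $x$, and obtain
\begin{equation}\label{eq: asymptotic}
|\Psi(x)-\iota(x)|=o(|\iota(x)|)\quad\text{as }x\to y .
\end{equation}

Let $|p|>L/r$. On the sphere $|x-y|=r$ the map $(\Psi-p)/|\Psi-p|$ has degree zero, by \eqref{eq: Psi bound}. On small spheres about $y$ it has degree one, by \eqref{eq: asymptotic}. So $\Psi$ takes the value $p$ in between. Thus
\begin{equation}\label{eq: onto}
\Psi(D)\supset\{p\,;\ |p|>L/r\}.
\end{equation}

\textit{Step 3: Absorption.} For $t>0$ let
\[
v(t)=|\iota(D\setminus\cT)\cap B_t(0)|,\qquad S_t=\{x\in D\setminus\cT\,;\ |\Psi(x)|<t\}\in\cF .
\]
Suppose that $p\in\iota(D\setminus\cT)$ and $L/r<|p|<t$. By \eqref{eq: onto}, $p=\Psi(x)$ for some $x\in D$. As $\iota$ is injective and $\Psi=\iota$ on $D\cap\cT$, the point $x$ lies in $S_t$. Hence $v(t)\leq c_0+|\Psi(S_t)|$ with $c_0=|B_{L/r}(0)|$.

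By \eqref{eq: asymptotic}, $S_t\subset\{d_y>s\}$ for some $s>0$. So we can apply Lemma~\ref{lem: volume} to $\iota_s$ and $S_t$. Since $|D\iota|^n=|\det D\iota|$, this gives $|\Psi(S_t)|\leq\theta|\iota(S_t)|$ with $\theta$ from \eqref{eq: theta}. Fix $\beta>1$ with $\theta\beta^n<1$. By \eqref{eq: asymptotic}, $\iota(S_t)\subset B_{\beta t}(0)$ for all large $t$. For these $t$ we have shown that
\[
v(t)\leq c_0+\theta\,v(\beta t).
\]
We iterate this inequality. Since $\theta^kv(\beta^kt)\leq(\theta\beta^n)^k|B_t(0)|\to0$, we get $v(t)\leq c_0/(1-\theta)$. Letting $t\to\infty$ gives
\[
\int_{B_r(y)\setminus\cT}|x-y|^{-2n}\,dx\leq|\iota(D\setminus\cT)|\leq\frac{c_0}{1-\theta}.
\]
The constants $r,c_0,\theta$ do not depend on $y$, and the density points of $\cT$ accumulate at $x_*$. So the claim follows from Fatou's lemma, with $O=B_{r/2}(x_*)$.
\end{proof}

\section{Uniqueness of the inverse problem}\label{sec: inverse}

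From now on $M=\Omega_1\sqcup\Omega_2$. We write $\one_j$ for the indicator function of $\Omega_j$. A subscript $j$ on $h,w,\sigma,Q,\omega,\kappa,\cE,G,P$ denotes the restriction to $\Omega_j$. By Lemma~\ref{lem: split}, assumption \eqref{eq: same data} implies that for all $f\in X(f_0)$ and $t<T$
\begin{equation}\label{eq: mass}
\Big(u(t)+\kappa\int_0^tu\,d\tau,\one_jh\Big)\quad\text{does not depend on }j .
\end{equation}

\subsection{The reachable states do not span}

Since $h\notin V$, the relation \eqref{eq: mass} does not pass directly to the closure $\cK_1$. We use the linearized equation to get around this.

\begin{lemma}\label{lem: proper}
If \eqref{eq: same data} holds, then $\cK_1\neq V$.
\end{lemma}

\begin{proof}
Let $U$ be the solution for the constant ramp $f_0$, and let $u_0=u(t_1)\in\cS_1$. Take $z_\delta$ and $y$ from Lemma~\ref{lem: linearization}. We apply \eqref{eq: mass} to the solution in \eqref{eq: scaling} and to the one with zero datum before $t_1$, and subtract. This shows that
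\begin{equation}\label{eq: mass z}
(z_\delta(t),\one_jh)+c_j+\eps\int_0^t(\kappa z_\delta,\one_jh)\,d\tau\quad\text{does not depend on }j,
\end{equation}
where $c_j=\int_0^{t_1}(\kappa u,\one_jh)\,d\tau$. The last term is $O(\eps t)$ by \eqref{eq: z}.

Let $t_0>0$, let $I\subset(t_0,\infty)$ be a compact interval, and put $k=GU(t_0)/t_0\in V$. Then $0\leq h-k=t_0^{-1}\int_0^{t_0}U^m\,d\tau\leq U(t_0)^m$, so $b_{t_0}(h-k)<\infty$. By Lemma~\ref{lem: linearization},
\begin{equation}\label{eq: lambda}
\int_I(z_\delta,\one_jh)\,dt\to\lambda_j^I(y):=\int_I\big(\cE(y,\one_jk)-b_t(\dot y,\one_j(h-k))\big)\,dt .
\end{equation}
Hence $\lambda_1^I(y)+|I|c_1=\lambda_2^I(y)+|I|c_2$.

Take $I=[\tau,\tau+1]$ and let $\tau\to\infty$. Then $\int_Ib_t(\dot y)\,dt\to0$. For $\varphi\in C_c^\infty(M)$, \eqref{eq: ramp} shows that $b_t(\varphi)$ is bounded for large $t$. So \eqref{eq: linear} and the boundedness of $y$ give $\int_Iy\,dt\weak0$ in $V$. Thus $\lambda_j^I(y)\to0$ and $c_1=c_2$. We conclude that $\lambda_1^I=\lambda_2^I$ for every $t_0$ and $I$, on the linear span $\mathcal Y$ of all solutions $y$ obtained in this way.

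If $y\in\mathcal Y$, then $\one_jy$ is also an $a$-solution. So Lemma~\ref{lem: energy} gives
\begin{equation}\label{eq: lambda bound}
|\lambda_j^I(y)|\leq C(t_0,I)\,\|\one_jy(0)\| .
\end{equation}

Suppose that $\cK_1=V$. Then there are $u_0\in\cS_1$ and $\varphi\in C_c^\infty(\Omega_1)$ with $0\leq\varphi\leq h$ and $(u_0,\varphi)>0$. Let $y^*\in\mathcal Y$ be the solution belonging to $u_0$. Since $z_\delta\geq0$, \eqref{eq: lambda} gives $\lambda_1^I(y^*)\geq\int_I\cE(y^*,\varphi)\,dt$. By weak continuity this is positive for $I=[2t_0,3t_0]$ and $t_0$ small. Now choose $y_k\in\mathcal Y$ with $y_k(0)\to\one_1y^*(0)$ in $V$. By \eqref{eq: lambda bound}, $\lambda_1^I(y_k)\to\lambda_1^I(y^*)>0$ and $\lambda_2^I(y_k)\to0$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorems~\ref{thm: main} and~\ref{thm: partial}}

Theorem~\ref{thm: main} is the case $f_0=1$, $A_j=\gamma_jI$ of Theorem~\ref{thm: partial}.

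\begin{proof}[Proof of Theorem~\ref{thm: partial}]
\textit{Step 1: We have $\cK_1=\cK_0$.} The trace of $\cF$ on $\Omega_j$ is the $\sigma$-algebra of the $j$th medium alone. By Theorem~\ref{thm: rigidity}, every measurable function on $\Omega_j$ is therefore the restriction of an $\cF$-measurable function on $M$.

By Proposition~\ref{prop: gradient}(ii), $E\one_1$ is constant on $\Omega_1$ and on $\Omega_2$. If the two constants were different, then $\Omega_1\in\cF$. This would give $E=I$ and $V=\cK_0\subset\cK_1$, contrary to Lemma~\ref{lem: proper}. So $E\one_1$ is a constant $\vartheta\in(0,1)$, and
\begin{equation}\label{eq: vartheta}
\int_{\Omega_1}g\,d\sigma=\vartheta\int_Mg\,d\sigma\quad\text{for all $\cF$-measurable }g\geq0 .
\end{equation}
With $\varsigma=\one_1-\vartheta$ we obtain the orthogonal decomposition
\[
L^2(\sigma)=L^2(\cF)\oplus\varsigma L^2(\cF).
\]

Since $\cK_0\subset\cK_1$, the projection $E_1$ of Proposition~\ref{prop: expectation} is the identity on the first summand and preserves the second. Write $E_1\varsigma=\varsigma\chi$ with $\chi\in L^2(\cF)$. Then $E_1(\varsigma g)=\varsigma\chi g$ for $g\in L^\infty(\cF)$, and so $\chi$ is an indicator function. As $\varsigma g_0\in W$, we have $h\varsigma\chi g_0\in V$, and hence $\chi\in H^1_{\rm loc}(M)$. Thus $\chi$ is constant on each $\Omega_j$. Since $\Omega_1\notin\cF$, it is constant on $M$. The case $\chi=1$ is excluded by Lemma~\ref{lem: proper}. Therefore $\chi=0$, $E_1=E_0$ and $\cK_1=\cK_0$.

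\textit{Step 2: The absorption coefficient is $\cF$-measurable.} Let $z\in L^\infty(M)$ with $Gz\in\cK_0$. For $\varphi\in C_c^\infty(M)$ we have
\[
\int_Mzh^{-1/m}\varphi\,d\sigma=\cE(Gz,h\varphi)=\cE(Gz,hE\varphi)=\int_Mzh^{-1/m}E\varphi\,d\sigma .
\]
So $zh^{-1/m}\in L^1(\sigma)$ is $\cF$-measurable.

Let $u$ solve \eqref{eq: PME} with $f=\lambda f_0$, $\lambda>0$. Fix $t\in(0,T)$ and put $\bar u=\int_0^tu\,d\tau$. By Step 1 and the last observation, $u(\tau)h^{-1/m}$ is $\cF$-measurable for $\tau\leq t$, and so is $\bar uh^{-1/m}$. The equation reads
\begin{equation}\label{eq: final equation}
G(\kappa\bar u)=\lambda th-\int_0^tu^m\,d\tau-Gu(t).
\end{equation}
Together with \eqref{eq: K0 measurable}, this shows that $G(\kappa\bar u)/h$ is $\cF$-measurable with values in $[0,\lambda t]$. Since $E_0=E$, we get $G(\kappa\bar u)\in\cK_0$. Hence $\kappa\bar uh^{-1/m}$ is $\cF$-measurable, and so is $\kappa\one_{\{\bar u>0\}}$. By \eqref{eq: final equation}, $\int_0^tu^m\,d\tau\geq\lambda th-C\lambda^{1/m}$. So the sets $\{\bar u>0\}$ exhaust $M$ as $\lambda\to\infty$, and $\kappa$ is $\cF$-measurable.

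For large $\lambda$ the $\cF$-measurable function $g=(u(t)+\kappa\bar u)h^{-1/m}\geq0$ is not zero. Indeed, otherwise \eqref{eq: final equation} gives $\int_0^tu^m\,d\tau=\lambda th$. Since $u^m\leq\lambda h$ by comparison, this means $u^m=\lambda h$ for a.e. time in $(0,t)$, which contradicts $u(0)=0$ and weak continuity. By \eqref{eq: mass}, $g$ has the same $\sigma$-integral over $\Omega_1$ and $\Omega_2$. So \eqref{eq: vartheta} gives $\vartheta=1/2$.

\textit{Step 3: The change of variables.} By \eqref{eq: vartheta}, a function on $\Omega_2$ has only one $\cF$-measurable extension to $M$. If the function $\varphi$ is bounded, this extension is $2E(\one_2\varphi)$. Let $F$ be the restriction to $\Omega_1$ of the extension of the identity map of $\Omega_2$. It is locally Lipschitz by Proposition~\ref{prop: gradient}(ii). For a Borel function $\varphi$ on $\R^n$ the pair $(\varphi\circ F,\varphi)$ is $\cF$-measurable. By \eqref{eq: vartheta}, $F$ therefore pushes $\sigma_1$ forward to $\sigma_2$, and
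\begin{equation}\label{eq: graph}
g|_{\Omega_1}=g|_{\Omega_2}\circ F\quad\text{a.e., for every $\cF$-measurable }g .
\end{equation}
Exchanging the roles of the two copies, we obtain a locally Lipschitz map $F'$. By \eqref{eq: graph} and its counterpart, $F'\circ F$ and $F\circ F'$ are a.e. the identity. In particular $F$ is injective outside a null set. The area formula, Proposition~\ref{prop: gradient}(i), Step 2 and \eqref{eq: graph} now give
\begin{equation}\label{eq: relations}
w_1=|\det DF|\,w_2\circ F,\qquad DF\,Q_1DF^{\mathsf T}=Q_2\circ F,\qquad\kappa_1=\kappa_2\circ F .
\end{equation}

The first two identities imply $\omega_1=\omega_2\circ F$. Since $\omega$ is comparable to $h^{1+1/m+n\alpha/2}$, the function
\[
\phi=\frac{h_1}{h_2\circ F}
\]
lies between two positive constants. The second identity in \eqref{eq: relations} then shows that $DF$ is bounded, and the same holds for $DF'$. As $\Omega$ is a Lipschitz domain, $F$ and $F'$ extend to Lipschitz maps of $\overline\Omega$ which are inverse to each other. By invariance of domain they preserve $\Omega$ and $\partial\Omega$. Using $wQ=h^2A$, we see that \eqref{eq: relations} is the same as \eqref{eq: gauge}.

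\textit{Step 4: The boundary values.} By continuity, $h_1$ and $h_2\circ F$ are comparable on $\overline\Omega$. Hence $F(\Gamma)=\Gamma$. The map $Y=P(f_0x)/h$ is $\cF$-measurable. On both copies it is continuous on $\Omega\cup\Gamma$ and equals the identity on $\Gamma$. So \eqref{eq: graph} gives $F=\mathrm{id}$ on $\Gamma$, and consequently $\phi=1$ on $\Gamma$.

Put $Rv=\phi\,(v\circ F)$. Let $v,v'\in H^1\cap L^\infty(\Omega)$, where $v'$ vanishes near $\partial\Omega\setminus\Gamma$. The product rule and \eqref{eq: gauge} give
\begin{equation}\label{eq: R}
\cE_1(Rv,Rv')=\cE_2(v,v')+\cE_1(\phi,R(vv')).
\end{equation}
For $\zeta\in C_c^\infty(\cO)$ choose $v=h_2$ and $v'=(\zeta/h_1)\circ F^{-1}$. Then $Rv=h_1$ and $R(vv')=\zeta$, and both $v'$ and $Rv'$ have the trace $g=\zeta/f_0$, extended by zero outside $\Gamma$. Thus
\begin{equation}\label{eq: Neumann}
\cE_1(\phi,\zeta)=\cE_1(h_1,P_1g)-\cE_2(h_2,P_2g).
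\end{equation}
If $\zeta\in C_c^\infty(\Omega)$, then $g=0$. This proves \eqref{eq: phi}. If $\Gamma=\partial\Omega$, then $\phi-1\in H_0^1(\Omega)$, and so $\phi=1$.

\textit{Step 5: Scalar conductivities.} If $A_1,A_2$ are scalar, then \eqref{eq: gauge} shows that $DF^{\mathsf T}DF$ is a.e. a multiple of $I$. Let $B'\subset\cO$ be a ball centered on $\Gamma$, and extend $F$ by the identity to the domain $\Omega\cup B'$. The extension is injective and locally Lipschitz, so it is real analytic by (G3). It equals the identity on the nonempty open set $B'\setminus\overline\Omega$. Hence $F=\mathrm{id}$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor: exact}}

\begin{proof}
Assume (i). We apply Theorem~\ref{thm: partial} with $f_0=\dist(\cdot,\partial\Omega\setminus\Gamma)$, or with $f_0=1$ if $\Gamma=\partial\Omega$. By Lemma~\ref{lem: split}, the right hand side of \eqref{eq: Neumann} vanishes for all $\zeta\in C_c^\infty(\cO)$. This is (ii).

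Assume (ii). Then the last term in \eqref{eq: R} vanishes. So $R$ preserves energies and traces of bounded $H^1$ functions that vanish near $\partial\Omega\setminus\Gamma$. As $R$ is bounded on $L^2$, the same holds on the closure of these functions in $H^1(\Omega)$. This closure contains $H_0^1(\Omega)$ and all Lipschitz functions vanishing on $\partial\Omega\setminus\Gamma$. Moreover, $R$ maps $H_0^1(\Omega)$ onto itself, because the image is closed and contains $C_c^\infty(\Omega)$. With \eqref{eq: gauge} it follows that
\[
RP_2g=P_1g,\qquad RG_2z=G_1(\phi^{1/m}z\circ F)
\]
for $z\in L^2(\Omega)$ and Lipschitz $g$ vanishing on $\partial\Omega\setminus\Gamma$. Applying $R$ to \eqref{eq: weak}, we see that the solutions in the two media are related by $u_1=\phi^{1/m}u_2\circ F$. Both terms in \eqref{eq: flux} are then the same for the two media, which proves (i).
\end{proof}

\end{document}
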